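\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newcommand{\Posf}{\Pos^{\mathrm f}}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\mk}{\mathfrak}
\newcommand{\mc}{\mathcal}

\begin{document}

\title{The topology of spaces of positive representations of compact surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the homeomorphism type of the space of unframed $\Theta$-positive representations of the fundamental group of any compact oriented surface of negative Euler characteristic. This includes the maximal representations into $\Sp(2n,\R)$. If the surface has boundary, the space is the product of a closed orthant, a vector space and an explicit quotient by a compact group, and forgetting the framing is a homotopy equivalence. If the surface is closed, the space is described by a single equation in a Levi subgroup. We deduce that the positive components are exactly the Cayley components, as conjectured by Bradlow, Collier, Garc\'ia-Prada, Gothen and Oliveira, and we count them for the exceptional groups.
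\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a compact connected oriented surface of genus $g$, with $k$ boundary components and Euler characteristic $\chi<0$. When $k\geq1$, Fock and Goncharov~\cite{FG} used ideal triangulations to parametrize positive representations of $\pi_1(S)$ into a split group. Their representations come with a \emph{framing}, that is, an invariant flag at each boundary component. Alessandrini, Guichard, Rogozinnikov and Wienhard~\cite{AGRW} found a noncommutative version of these coordinates. They proved that the space of framed maximal representations into $\Sp(2n,\R)$ is homeomorphic to
\[\bigl(\Sym^+(n,\R)^{3|\chi|}\times \mathrm O(n)^{1-\chi}\bigr)/\mathrm O(n).\]
Guichard, Rogozinnikov and Wienhard~\cite{GRW} extended this to all groups with a $\Theta$-positive structure in the sense of~\cite{GW}.

These theorems need a boundary and a framing. For the space of representations itself, the two papers obtain the number of connected components. Here we remove both restrictions, for all $\Theta$-positive structures.

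Throughout, $G$ is an open subgroup of the group of real points of a connected algebraic group, and its Lie algebra $\mk g$ is simple and carries a $\Theta$-positive structure. The structure determines a split subalgebra $\mk g_\Theta$ of rank $r=|\Theta|$, an integer $m$, and a semisimple subgroup $H$ of the Levi subgroup, with Cartan involution $\theta$ and Cartan decomposition $H=K\exp(\mk s)$ (see Section~\ref{sec:lie}):
\begin{center}\small
\begin{tabular}{l|l|l|l}
$\mk g$ & $\mk g_\Theta$ & $\mk h$ & $m$\\ \hline
split, $\Theta=\Delta$ & $\mk g$ & $0$ & $0$\\
Hermitian of tube type & $\mk{sl}_2\R$ & $\mk{sl}_n\R$, $\mk{sl}_n\C$, $\mk{su}^*_{2n}$, $\mk{so}_{1,n}$, $\mk e_{6(-26)}$ & $1$\\
$\mk{so}_{p,q}$, $2<p<q$ & $\mk{so}_{p,p-1}$ & $\mk{so}_{1,q-p+1}$ & $p-1$\\
$\mk f_{4(4)}$, $\mk e_{6(2)}$, $\mk e_{7(-5)}$, $\mk e_{8(-24)}$ & $\mk g_{2(2)}$ & $\mk{sl}_3\R$, $\mk{sl}_3\C$, $\mk{su}^*_6$, $\mk e_{6(-26)}$ & $3$
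\end{tabular}
\end{center}
We put $d=|\chi|\dim\mk g_\Theta$. The space of conjugacy classes of positive representations is denoted by $\Pos(S,G)$, and its framed version by $\Posf(S,G)$.

\subsection{Surfaces with boundary}

\begin{teo}\label{teo:boundary}
If $k\geq1$, then $\Pos(S,G)$ is homeomorphic to
\[[0,\infty)^{kr}\times\R^{d-kr}\times\bigl(\mk s^{(2m+1)|\chi|}\times K^{1-\chi}\bigr)/K,\]
where $K$ acts by simultaneous conjugation. The forgetful map $\Posf(S,G)\to\Pos(S,G)$ is a homotopy equivalence, and $\Pos(S,G)$ has the homotopy type of $K^{1-\chi}/K$.
\end{teo}

For Hermitian groups of tube type, the positive representations are the maximal ones~\cite{BIW}. Thus the space of maximal representations into $\Sp(2n,\R)$ is homeomorphic to
\[[0,\infty)^k\times\R^{3|\chi|-k}\times\bigl(\Sym_0(n,\R)^{3|\chi|}\times \mathrm O(n)^{1-\chi}\bigr)/\mathrm O(n),\]
where $\Sym_0$ denotes traceless symmetric matrices.

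\subsection{Closed surfaces}

The group $H$ acts on its symmetric space $X=\exp(\mk s)$ by $h\cdot x=hx\theta(h)^{-1}$. Put $N=m(4g-4)$ and
\[Y=\Bigl\{(a_i,b_i,x_j)\in H^{2g}\times X^N\ \Big|\ \prod_{i=1}^g[a_i,b_i]\;x_1x_2^{-1}\cdots x_{N-1}x_N^{-1}=1\Bigr\}.\]
The group $H$ acts on $Y$, by conjugation on the $a_i$ and $b_i$ and as above on the $x_j$.

\begin{teo}\label{teo:closed}
If $\Sigma$ is closed of genus $g\geq2$, then $\Pos(\Sigma,G)$ is homeomorphic to $\R^d\times Y/H$.
\end{teo}

For $\Sp(2n,\R)$ the factor $\R^d$ can be absorbed into determinants. The space of maximal representations of $\pi_1(\Sigma)$ is then the space of solutions of the same equation with $a_i,b_i\in\GL(n,\R)$ and $x_1,\dots,x_{4g-4}\in\Sym^+(n,\R)$, modulo $\GL(n,\R)$. The homeomorphisms in both theorems depend on choices, and we claim no equivariance under the mapping class group.

\subsection{Comparison with the Cayley correspondence}

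Using Higgs bundles, Bradlow, Collier, Garc\'ia-Prada, Gothen and Oliveira~\cite{BCGGO} constructed a union $\mc P_e(G)$ of components of the character variety of $\Sigma$, called the \emph{Cayley components}. Part~(1) of the conjecture in their introduction says that $\mc P_e(G)$ is the set of all positive representations. They record that this is known for the first three rows of the table, by~\cite{FG,BIW,ABCGGO,BP} among others, and that $\mc P_e(G)$ always consists of positive representations. The converse was left open for the exceptional row. Positivity depends only on the adjoint representation, so we state the result for adjoint groups.

\begin{teo}\label{teo:cayley}
Let $G$ be the group of all real points of an adjoint group. Then $\Pos(\Sigma,G)=\mc P_e(G)$.
\end{teo}

\begin{teo}\label{teo:count}
For such a group $G$, the number of connected components of $\Pos(\Sigma,G)$ is $3$, $3$, $2$, $1$ for $\mk f_{4(4)}$ \textup(with $\Theta\neq\Delta$\textup), $\mk e_{6(2)}$, $\mk e_{7(-5)}$, $\mk e_{8(-24)}$ respectively. It is $1$ for the Hermitian algebra $\mk e_{7(-25)}$.
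\end{teo}

The enumeration of Cayley components is discussed in~\cite[Section~7]{BCGGO}, where the value for $\mk e_{8(-24)}$ appears as an expectation (Remark~7.23).

\subsection{Earlier work}

Our coordinates use the abelianization procedure of Gaiotto, Moore and Neitzke~\cite{GMN}, whose noncommutative forms were developed in~\cite{GK,KR}. For $\Sp(2n,\R)$, the idea of selecting a canonical non-expanding fixed point at the boundary is due to Strubel~\cite{Str}, who used it to construct Fenchel--Nielsen coordinates. One-sided limits of positive maps are studied in~\cite{GLW,FTWZ}. Gluing along a closed curve appears in~\cite{FG,BD,Str}, and for general $\Theta$ in~\cite{FTWZ}. Section~\ref{sec:cayley} uses the method of equivariant nonabelian Hodge theory, as in~\cite{GPW,ALS}.

\subsection*{Structure of the paper}

Section~\ref{sec:lie} recalls positive structures and computes the Bruhat decomposition of positive elements. In Section~\ref{sec:coord} we construct coordinates on $\Posf(S,G)$ that display the boundary holonomies. Theorem~\ref{teo:boundary} is proved in Section~\ref{sec:boundary}, Theorem~\ref{teo:closed} in Section~\ref{sec:closed}, and Theorems~\ref{teo:cayley} and~\ref{teo:count} in Section~\ref{sec:cayley}.

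\section{Positive structures, flags}\label{sec:lie}

This section fixes notation and collects the Lie theory that we need.

\subsection{Positive structures}

Let $P=UL$ and $P^-=U^-L$ be the opposite parabolic subgroups defined by the set $\Theta\subset\Delta$ of simple restricted roots. They are conjugate, and we denote by $\infty$ and $0$ their fixed points in $\mc F=G/P$. We identify $U$ with the set $U\cdot0$ of flags transverse to $\infty$. Let $A=\exp(\mk a_\Theta)$ be the split component of the center of $L$. For $\beta\in\Theta$, let $\mk u_\beta$ be the weight space of $\mk a_\Theta$ containing the root space $\mk g_\beta$. These spaces generate $\mk u$, and abelianization gives a homomorphism $\pi\colon U\to\bigoplus_\beta\mk u_\beta$.

We use the following results of~\cite{GW,GLW}; see also~\cite[Section~2]{GRW}.
\begin{itemize}
\item[(P1)] Each $\mk u_\beta$ contains a closed convex cone $c_\beta$, with nonempty interior and containing no line, that every element of $L$ sends to $\pm c_\beta$. The form $2\beta$ is not a weight of $\mk a_\Theta$. There is at most one root $\beta_\Theta\in\Theta$ for which $\mk u_\beta$ is not a line.
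\item[(P2)] There are a Cartan involution $\theta$ and elements $e_\beta\in\mathring c_\beta$ such that $e_\beta$, $f_\beta=-\theta e_\beta$ and $h_\beta=[e_\beta,f_\beta]$ are Chevalley generators of a split simple subalgebra $\mk g_\Theta$ with Cartan subalgebra $\mk a_\Theta$. The stabilizer $L_0\subset L$ of all the cones acts transitively on $\prod_\beta\mathring c_\beta$. The stabilizer of $(e_\beta)_\beta$ is the maximal compact subgroup $K=L_0^\theta$.
\item[(P3)] Fix a reduced word $(\beta_1,\dots,\beta_l)$ for the longest element of the Weyl group of $\mk g_\Theta$. The map $(v_j)\mapsto\exp(v_1)\cdots\exp(v_l)$ is a homeomorphism from $\prod_j\mathring c_{\beta_j}$ onto a semigroup $U_{>0}$. This semigroup is a connected component of the set of elements of $U$ transverse to $0$.
\end{itemize}
We have $L_0=A\times H$, where $H=K\exp(\mk s)$ has Lie algebra $\mk h=[\mk l,\mk l]=\mk k\oplus\mk s$. Let $m$ be the number of indices $j$ with $\beta_j=\beta_\Theta$. Note that $\dim\mk g_\Theta=r+2l$.

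The space $\mk g_\beta$ is the lowest weight space of $\mk u_\beta$. Apply a regular one-parameter subgroup of the maximal split torus to a generic point of $c_\beta$, or of its dual cone, and rescale. In the limit we see that
\begin{equation}\label{eq:extreme}
\parbox{0.85\textwidth}{$c_\beta\cap\mk g_\beta\neq\{0\}$, and some nonzero linear form on $\mk u_\beta$ is nonnegative on $c_\beta$ and vanishes on every root space other than $\mk g_\beta$.}
\end{equation}

Put $n_\beta=\exp(e_\beta)\exp(-f_\beta)\exp(e_\beta)$ and $\omega=n_{\beta_1}\cdots n_{\beta_l}$. The element $\omega$ is the image of $\bigl(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr)$ under the principal homomorphism $\SL(2,\R)\to G$ of $\mk g_\Theta$. It exchanges $0$ and $\infty$, its square is central, and $\omega^4=1$.

\begin{lem}\label{lem:weyl}
Conjugation by $n_\beta$ acts on $\mk a_\Theta$ as the simple reflection. It acts on $H$ as $\theta$ if $\beta=\beta_\Theta$, and trivially otherwise. In particular $\hat L=L_0\sqcup L_0\omega$ is a group.
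\end{lem}

\begin{proof}
The first assertion is standard. The group $K$ fixes $e_\beta$ and $f_\beta$, so it commutes with $n_\beta$. If $\mk u_\beta$ is a line, then $\mk h$ acts trivially on $\mk u_{\pm\beta}$, so $H$ commutes with $n_\beta$.

Let $\beta=\beta_\Theta$. The element $n_\beta$ is fixed by $\theta$ and normalizes $\mk l$, hence it preserves $\mk s$. The $\mk{sl}_2$-module $\mk u_{-\beta}\oplus\mk l\oplus\mk u_\beta$ is a sum of trivial and adjoint modules. Therefore $n_\beta$ acts on $\mk l$ as an involution whose fixed space is $\ker(\ad e_\beta)$. By (P2) this kernel meets $\mk s$ trivially, so $n_\beta$ acts on $\mk s$ by $-1$.
\end{proof}

\subsection{Configurations of flags}

For $x,y\in U$ write $x<y$ if $x^{-1}y\in U_{>0}$, and $x\leq y$ if $x^{-1}y$ lies in the closure of $U_{>0}$. Since $U_{>0}$ is an open semigroup, each of $x<y\leq z$ and $x\leq y<z$ implies $x<z$. The group $P_0=UL_0$ preserves this order.

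A tuple $(F_0,\dots,F_p)$ of flags, with $p\geq2$, is \emph{positive} if there is $\psi\in G$ with $\psi\infty=F_0$ and $\psi^{-1}F_1<\dots<\psi^{-1}F_p$. We call $\psi$ a \emph{chart} at $F_0$. As in~\cite{GRW}, the signs of the cones are kept fixed. The other choices of signs are conjugate to ours under the real points of the adjoint group. We need one more known fact~\cite[Section~2.3]{GRW}.
\begin{itemize}
\item[(P4)] Positivity is invariant under cyclic permutations, and $\omega U_{>0}\cdot0=U_{>0}^{-1}\cdot0$.
\end{itemize}
If $\ell\in L$ conjugates one element of $U_{>0}$ into $U_{>0}$, then $\ell\in L_0$, as one sees by applying $\pi$ and (P1). So the charts at $F_0$ form a single coset $\psi P_0$, which is determined by any subtriple containing $F_0$.

A map $\xi$ from a cyclically ordered set to $\mc F$ is \emph{positive} if it sends cyclically ordered tuples to positive tuples. Equivalently, for one and then for every point $a$, the map is increasing on the complement of $a$ in a chart at $\xi(a)$. For $a\neq b$, let $\Pi(a,b)$ be the set of charts $\psi$ at $\xi(a)$ with $\psi0=\xi(b)$. It is a coset of $L_0$, and (P4) gives
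\begin{equation}\label{eq:flip}
\Pi(b,a)=\Pi(a,b)\,\omega.
\end{equation}

\subsection{Bruhat decomposition}

Every $u\in U_{>0}$ is transverse to $0$, so there is a unique $n(u)\in L\omega$ with $u\in U^-n(u)U^-$. The map $n$ commutes with conjugation by $L_0$.

\begin{lem}\label{lem:bruhat}
There is a homeomorphism $U_{>0}\simeq\R^l\times X^m$ under which
\[n(t_1,\dots,t_l,x_1,\dots,x_m)=\exp\Bigl(\sum_jt_j\eta_j\Bigr)\,x_1x_2^{-1}x_3\cdots x_m^{\pm1}\,\omega,\]
where the $\eta_j$ are the positive coroots of $\mk g_\Theta$. The group $H$ acts diagonally on $X^m$ and trivially on $\R^l$. The group $A$ acts trivially on $X^m$ and freely by translations on $\R^l$.
\end{lem}

\begin{proof}
Write $v\in\mathring c_\beta$ as $e^t\Ad(y)e_\beta$ with $y\in H$. If $\beta=\beta_\Theta$, put $x=y\theta(y)^{-1}\in X$. Together with (P3) this defines the homeomorphism, and the actions are as stated.

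Let $U_\beta^-=\exp(\mk u_{-\beta})$. A computation in $\SL(2,\R)$ gives $\exp(v)\in U^-_\beta\,n_v\,U^-_\beta$, where $n_v=\exp(th_\beta)\,yn_\beta y^{-1}$. By Lemma~\ref{lem:weyl}, $n_v=\exp(th_\beta)\,x\,n_\beta$ if $\beta=\beta_\Theta$, and $n_v=\exp(th_\beta)\,n_\beta$ otherwise.

Let $w=n_{v_1}\cdots n_{v_{j-1}}$. We have $U^-=U^-_{\beta_j}U'$, where $U'$ corresponds to the other negative weights of $\mk a_\Theta$ and is normalized by $n_{v_j}$. Since the word is reduced, $wU^-_{\beta_j}w^{-1}\subset U^-$. Hence $wU^-n_{v_j}\subset U^-wn_{v_j}U^-$. By induction $n(u)=n_{v_1}\cdots n_{v_l}$. Moving the elements $n_{\beta_j}$ to the right with Lemma~\ref{lem:weyl} gives the formula.
\end{proof}

\section{Coordinates for framed local systems}\label{sec:coord}

In this section and the next, $k\geq1$. We replace a framed local system by a local system with structure group $\hat L$ on $S$ minus finitely many points.

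\subsection{Framed representations}

The set $\mc C$ of boundary components of the universal cover of $S$ has a dense cyclic order. A \emph{positive framing} of $\rho\colon\pi_1(S)\to G$ is an equivariant positive map $\xi\colon\mc C\to\mc F$, and $\rho$ is \emph{positive} if it admits one. The spaces $\Posf(S,G)$ and $\Pos(S,G)$ carry the quotient topologies.

Along each boundary component, the charts of $\xi$ form a $P_0$-local system. Its quotient by $U$ is an $L_0$-local system, which we call the \emph{boundary Levi system}.

Let $T=2|\chi|$. Let $\mc R$ be the set of tuples $(A_i,B_i,C_j,u_\tau)\in L_0^{2g+k}\times U_{>0}^T$ satisfying
\begin{equation}\label{eq:relation}
C_1\cdots C_k\prod_{i=1}^g[A_i,B_i]\prod_{\tau=1}^Tn(u_\tau)=1.
\end{equation}

\begin{prop}\label{prop:coord}
The space $\Posf(S,G)$ is homeomorphic to $\mc R/L_0$, in such a way that $C_j$ is the holonomy of the $j$-th boundary Levi system.
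\end{prop}

The proof uses a topological lemma, which also holds for closed surfaces.

\begin{lem}\label{lem:disc}
Let $B$ be a nonempty finite subset of the interior of $S$. Let $\mc O$ be a double cover of $S\smallsetminus B$ that is nontrivial around each point of $B$. Then any section of $\mc O$ over $\partial S$ extends to the complement of some disc containing $B$.
\end{lem}

\begin{proof}
The obstruction class in $H^1(S\smallsetminus B,\partial S;\Z/2)$ is dual to an embedded $1$-manifold in the interior of $S$ with boundary $B$. The section extends to the complement of any such representative. As $S$ is connected and $B\neq\varnothing$, the closed components can be absorbed into the others by band sums, which preserve the class. What remains is a disjoint union of arcs, and it lies in a disc.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coord}]
Fix an ideal triangulation of $S$. It has $T$ triangles. Let $B$ be the set of their centers.

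\emph{One triangle.} Consider a triangle with vertices $a,b,c$ in counterclockwise order. Equip it with the trivial $G$-local system and the flags $(F_a,F_b,F_c)=(\infty,0,u\cdot0)$, where $u\in U_{>0}$. The segments from the center to the vertices cut it into three sectors. Over the sector containing a side $xy$, take the set $\Pi(x,y)\sqcup\Pi(y,x)$. By~\eqref{eq:flip} it is an $\hat L$-torsor.

There is a unique element in the unipotent radical of the stabilizer of $F_x$ that sends $F_y$ to $F_z$. Left multiplication by it maps $\Pi(x,y)$ to $\Pi(x,z)$, and we use it to glue the sectors $xy$ and $xz$. We obtain an $\hat L$-local system $Q_u$ on the triangle minus its center. The quotient $Q_u/L_0$ is a double cover that does not depend on $u$; its sheets over a sector are the two ends of the side.

Go clockwise around the center, starting from the sector $ab$. The three gluing elements are $u$, then $uu'u^{-1}$, then $u''$, for some $u',u''\in U^-$. Their product $u''uu'$ exchanges $\infty$ and $0$, so it lies in $L\omega$. Hence the monodromy of $Q_u$ in the frame $1\in\Pi(a,b)$ is $n(u)$.

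\emph{Gluing the triangles.} The double covers glue to a double cover $\mc O$ of $S\smallsetminus B$. It has a distinguished section over $\partial S$, given by the nearby end of each side.

A framed local system that is positive on each triangle is obtained by gluing the above models along the edges, by isomorphisms that match the flags. It is positive if and only if each gluing matches the two torsors $\Pi(x,y)$. Indeed this is necessary, and it is sufficient by adding one triangle at a time in the universal cover, using a chart at $x$. Such a gluing is the same as an isomorphism between the $\hat L$-torsors of the two adjacent sectors that is compatible with $\mc O$. Also, a local system with a frame on a punctured disc is determined by its monodromy, up to unique isomorphism.

Consequently a positive framed local system, with a chosen element of $\Pi(a,b)$ in each triangle, is equivalent to the following data:
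\begin{itemize}
\item an $\hat L$-local system $Q$ on $S\smallsetminus B$ with an identification $Q/L_0=\mc O$;
\item for each triangle $\tau$, a frame of $Q$ over the sector $ab$ in the sheet $a$, and an element $u_\tau\in U_{>0}$ such that the clockwise monodromy in this frame is $n(u_\tau)$.
\end{itemize}
Changing a frame by an element of $L_0$ conjugates $u_\tau$. Near a boundary component, the local system was modified only by elements of the unipotent radical of the stabilizer of its flag. So the distinguished sheet of $Q$ is the boundary Levi system.

\emph{Normal form.} Apply Lemma~\ref{lem:disc} to $\mc O$, obtaining a disc $D$ and a section outside it. Choose standard generators of $\pi_1(S\smallsetminus B)$, based on $\partial D$, with relation $\prod\gamma_j\prod[\alpha_i,\alpha_i']\prod\delta_\tau=1$. Here the $\delta_\tau$ are clockwise loops in $D$ around the centers, the $\gamma_j$ are peripheral, and the $\gamma_j,\alpha_i,\alpha_i'$ lie outside $D$.

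Choose a frame of $Q$ at the base point, in the sheet given by the section. The holonomies $C_j,A_i,B_i$ of $\gamma_j,\alpha_i,\alpha_i'$ lie in $L_0$, and $C_j$ is the holonomy of the distinguished sheet. Transport the frame along the tail of $\delta_\tau$ to the sector $ab$ of $\tau$, adding one turn around the center if this is needed to reach the sheet $a$. In these frames the above data are exactly a point of $\mc R$. The remaining choice is the frame at the base point.

Both constructions are given by continuous formulas in finitely many group elements, and frames can locally be chosen continuously. The bijection is therefore a homeomorphism.
\end{proof}

\subsection{Splitting off the center}\label{sec:split}

Decompose $A_i,B_i,C_j$ along $L_0=A\times H$, with $H$-components $a_i,b_i,c_j$. Decompose the $u_\tau$ by Lemma~\ref{lem:bruhat}. Since $\omega$ acts on $H$ as $\theta^m$, equation~\eqref{eq:relation} splits into two independent equations. The first is
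\begin{equation}\label{eq:H}
c_1\cdots c_k\prod_i[a_i,b_i]\;x_1x_2^{-1}\cdots x_{mT-1}x_{mT}^{-1}\;\omega^T=1,
\end{equation}
where $\omega^T\in K$ is central because $T$ is even.

The second is a linear equation with values in $\mk a_\Theta$. Its unknowns are the logarithms of the $A$-components and the parameters $t\in\R^{lT}$. Since the coroots span $\mk a_\Theta$, it can be solved for $t$ whatever the $A$-components are. The group $A$ acts freely by translations on its solutions. The quotient is a vector space $V$ of dimension
\[(2g+k)r+lT-2r=|\chi|(r+2l)=d,\]
and the logarithms of the $A$-components give a linear surjection $V\to\mk a_\Theta^{2g+k}$.

For $\ell\in L_0$, let $\lambda_\beta(\ell)$ be the logarithm of the smallest modulus of an eigenvalue of $\ell$ on $\mk u_\beta$. This is a continuous class function, and
\begin{equation}\label{eq:shift}
\lambda_\beta(\exp(z)h)=\beta(z)+\lambda_\beta(h)\qquad(z\in\mk a_\Theta,\ h\in H).
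\end{equation}

\begin{cor}\label{cor:framed}
Let $Z=(\mk s^{(2m+1)|\chi|}\times K^{1-\chi})/K$. There is a homeomorphism $\Posf(S,G)\simeq\R^{kr}\times\R^{d-kr}\times Z$ whose first $kr$ coordinates are the functions $\lambda_\beta(C_j)$.
\end{cor}

\begin{proof}
Solving~\eqref{eq:H} for $c_1$ gives $\mc R/L_0\simeq V\times(H^{1-\chi}\times X^{mT})/H$. The second factor is $Z$. This is clear if $\mk s=0$; otherwise normalize $x_1=1$ and use the Cartan decomposition. By~\eqref{eq:shift}, the $\lambda_\beta(C_j)$ are $kr$ independent linear forms on $V$ plus continuous functions on $Z$. A translation of $V$ depending continuously on the point of $Z$ turns them into coordinates.
\end{proof}

\section{Topology of the space of unframed representations}\label{sec:boundary}

We show that the forgetful map has a continuous section, whose image is defined by the inequalities $\lambda_\beta(C_j)\geq0$.

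\subsection{Weakly attracting flags}

A fixed flag $F$ of an element of $G$ is \emph{weakly attracting} if all eigenvalues of the derivative on $T_F\mc F$ have modulus at most $1$. The space $T_\infty\mc F$ is dual to $\mk u$, which is generated by the $\mk u_\beta$. So $\infty$ is weakly attracting for $u\ell\in P_0$ if and only if $\lambda_\beta(\ell)\geq0$ for all $\beta\in\Theta$.

\begin{lem}\label{lem:unique}
Let $u\in U_{>0}^{\pm1}$ and $\ell\in L_0$. If $\infty$ is weakly attracting for $u\ell$, then $u\ell$ has no other weakly attracting fixed flag.
\end{lem}

\begin{proof}
Suppose that $F\neq\infty$ is another one. By the Bruhat decomposition, $F=u_0\ell_0w\infty$ with $u_0\in U$ and $\ell_0\in L$, where $w\neq1$ is an element of the restricted Weyl group, of minimal length in its double coset under the Weyl group of $L$. Let $P'$ be the stabilizer of $F'=\ell_0w\infty$. Let $W$ be the image of $\mk u\cap\mk p'$ in $\bar{\mk u}=\bigoplus_\beta\mk u_\beta$.

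The element $\gamma=u_0^{-1}u\ell u_0$ lies in $P\cap P'$. This closed group contains $A$, and conjugation by suitable elements of $A$ contracts $U$. Hence $\ell\in P'$ and $\gamma\ell^{-1}\in U\cap P'$. Thus $W$ is $\ell$-invariant, and
\begin{equation}\label{eq:cobound}
\pi(u)-(1-\Ad\ell)\,\pi(u_0)\in W.
\end{equation}

Consider the linear forms on $\bar{\mk u}$ that vanish on $W$ and are nonnegative on all the $c_\beta$. They form a closed convex $\ell$-invariant cone containing no line. We claim that it is not $\{0\}$. By minimality, $w$ and $w^{-1}$ preserve the signs of the roots of $L$. Choose a simple root $\beta$ with $w^{-1}\beta<0$. Then $\beta\in\Theta$, and $w^{-1}\beta$ is not a root of $L$. So $\mk u\cap\Ad(w)\mk p$ is a sum of root spaces other than $\mk g_\beta$. The form in~\eqref{eq:extreme}, composed with $\pm\Ad(\ell_0)^{-1}$, therefore belongs to the cone.

By Brouwer's theorem the cone contains a form $\phi\neq0$ with $\phi\circ\Ad\ell=s\phi$ for some $s>0$. The number $s$ is an eigenvalue of $\gamma$ on $\mk u$, so $s\geq1$. It is also an eigenvalue of $\gamma$ on $\mk u/(\mk u\cap\mk p')\subset T_{F'}\mc F$, so $s\leq1$. Now~\eqref{eq:cobound} gives $\phi(\pi(u))=0$. This is impossible, because $\pm\pi(u)$ lies in the interior of $\prod_\beta c_\beta$.
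\end{proof}

\begin{prop}\label{prop:canonical}
Let $\rho$ be positive. Each $\rho(\gamma_j)$ has a unique weakly attracting fixed flag. These flags define a positive framing, which depends continuously on $\rho$.
\end{prop}

\begin{proof}
Let $\xi$ be a positive framing. For $b\neq b'$ in $\mc C$, choose $c$ with $(b,b',c)$ cyclically ordered. Let $D(b,b')$ be the set of flags $F$ such that $(\xi(b),F,\xi(b'),\xi(c))$ is positive. In a chart at $\xi(b)$ it is $\{F<\xi(b')\}$, so it is open, nonempty and independent of $c$. In a chart at $\xi(c)$ it is $\{\xi(b)<F<\xi(b')\}$.

\emph{A limit flag.} Let $a\in\mc C$ be fixed by $\gamma=\gamma_j$, let $b\neq a$, and put $b_i=\gamma^ib$. The sequence $(b_i)_{i\geq0}$ tends to $a$ monotonically. We assume that it increases, the other case being symmetric. Choose $c$ with $(c,b_0,a)$ cyclically ordered. In a chart at $\xi(c)$, the sequence $y_i=\xi(b_i)$ increases and is bounded by $\xi(a)$. The cones contain no line, so $\pi(y_i)$ converges. By (P3), an element $u\in U_{>0}$ tends to $1$ as $\pi(u)\to0$. Hence $(y_i)$ is a Cauchy sequence for a left invariant metric on $U$. Its limit $y$ is fixed by $\rho(\gamma)$. For the same reason, the sets $\rho(\gamma)^iD(b_0,b_1)=D(b_i,b_{i+1})$ shrink to $y$.

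\emph{The flag $y$ is weakly attracting.} Embed $\mc F$ equivariantly in a projective space that it spans, using the Pl\"ucker embedding. The open set $D(b_0,b_1)$ also spans this space. So one of its points has a nonzero component in the sum of the generalized eigenspaces of $\rho(\gamma)$ of largest modulus. Its iterates tend to $y$, so $y$ is an eigenline for an eigenvalue of largest modulus. This proves the claim.

\emph{Positivity.} Set $\xi'(a)=y$, do this for each $j$, and extend equivariantly. Let $(a',a,a'')$ be cyclically ordered. In a chart at a point between $a''$ and $a'$, we have for large $i$
\[\xi(a')<y_i\leq y\leq\xi(a)<\xi(a'').\]
Thus $\xi'(a)\in D(a',a'')$. Given finitely many points $a_1,\dots,a_p$ of $\mc C$, surround them by disjoint intervals $[a_i',a_i'']$. The tuple of all $\xi(a_i'),\xi(a_i'')$ is positive. It stays positive when the flags $\xi'(a_i)$ are inserted one at a time, as a chart at $\xi(a_i')$ shows. Hence $\xi'$ is positive.

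\emph{Uniqueness and continuity.} In a chart belonging to the set $\Pi(a,b)$ of $\xi'$, the element $\rho(\gamma)$ satisfies the hypotheses of Lemma~\ref{lem:unique}. This gives uniqueness. Being a weakly attracting fixed flag is a closed condition on $G\times\mc F$, and $\mc F$ is compact, so uniqueness implies continuity.
\end{proof}

\subsection{Proof of Theorem~\ref{teo:boundary}}

Proposition~\ref{prop:canonical} gives a continuous section of the forgetful map. It is a homeomorphism from $\Pos(S,G)$ onto the subset of $\Posf(S,G)$ where all $\lambda_\beta(C_j)\geq0$. By Corollary~\ref{cor:framed} this subset is $[0,\infty)^{kr}\times\R^{d-kr}\times Z$, and it is a deformation retract of $\Posf(S,G)$. So the section is a homotopy equivalence, and so is its left inverse. Finally, scaling $\mk s$ retracts $Z$ onto $K^{1-\chi}/K$. \qed

\section{Closed surfaces}\label{sec:closed}

Let $\Sigma$ be closed of genus $g\geq2$. We cut it along one curve and apply Proposition~\ref{prop:coord}.

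A representation $\rho$ of $\pi_1(\Sigma)$ is \emph{positive} if there is an equivariant positive map $\xi$ from a nonempty invariant subset of the circle $\partial_\infty\pi_1(\Sigma)$ to $\mc F$. In that case $\xi$ extends to a continuous positive map on the circle and $\rho$ is Anosov. In particular $\xi(\gamma^+)$ is the attracting fixed flag of $\rho(\gamma)$ for every $\gamma\neq1$. Positive representations are reductive and form a union of components of the character variety. For these facts see~\cite{GLW,BGLPW,FTWZ}.

\subsection{Gluing}

Fix an oriented nonseparating simple closed curve $\gamma$. Let $S$ be the surface obtained by cutting along it; it has genus $g-1$ and two boundary components. We number them so that $\gamma_1$ corresponds to $\gamma$ and $\gamma_2$ to $\gamma^{-1}$.

Call $\ell\in L_0$ \emph{expanding} if $\lambda_\beta(\ell)>0$ for all $\beta$. Then, for every $u\in U$, a power of $(u\ell)^{-1}$ contracts a left invariant metric on $U$. So $u\ell$ has a unique fixed point in $U=P_0/L_0$. This point attracts all backward orbits and depends continuously on $u\ell$.

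\begin{prop}\label{prop:glue}
The space $\Pos(\Sigma,G)$ is homeomorphic to the moduli space of positive framed local systems on $S$ with $C_1$ expanding, equipped with an isomorphism between the two boundary Levi systems over $\gamma$.
\end{prop}

\begin{proof}
By the preceding remark, a $P_0$-local system on a circle with expanding Levi holonomy has a unique flat reduction to $L_0$. So an isomorphism of the boundary Levi systems lifts uniquely, and continuously, to an isomorphism of the $P_0$-local systems of charts.

The lifts of $\gamma$ cut the universal cover of $\Sigma$ into regions. For a region $R$, let $\mc C_R$ be the set of attracting endpoints of its boundary lines. It is identified with the set of boundary components of $R$, with the same cyclic order. If $\rho$ is positive, the restrictions of $\xi$ to the sets $\mc C_R$ define a positive framing on $S$, which depends continuously on $\rho$. The element $C_1$ is expanding. Two adjacent regions give the same charts at their common point, namely the charts of $\xi$. This defines the map in one direction.

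Conversely, glue a positive framed local system on $S$, with $C_1$ expanding, by an isomorphism of the systems of charts. We obtain a representation $\rho$ and an equivariant map $\xi$ on the orbit of $\gamma^+$. This map is positive on each $\mc C_R$, and adjacent regions have the same charts at their common point. We must show that $\xi$ is positive.

We argue by induction over finite connected unions of regions. Suppose that $\xi$ is positive on the corresponding union $\mc W$ of sets $\mc C_R$, and attach a region $R'$ to a region $R$ of the union. We may assume that they meet along the axis of $\gamma$. Order the complement of $\gamma^+$ in the circle linearly. By symmetry we may assume that $\mc W\smallsetminus\{\gamma^+\}$ lies before $\gamma^-$ and $\mc C_{R'}\smallsetminus\{\gamma^+\}$ lies after it.

Work in a common chart of $R$ and $R'$ at $\xi(\gamma^+)$. It is also a chart for $\mc W$, so $\xi$ is increasing on both sets. Let $y_0\in U$ be the fixed point of $\rho(\gamma)$, and let $b\in\mc C_R\smallsetminus\{\gamma^+\}$. The points $\gamma^{-i}b$ increase to $\gamma^-$, and their images increase to $y_0$. For $a\in\mc W\smallsetminus\{\gamma^+\}$ and large $i$ we therefore have
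\[\xi(a)<\xi(\gamma^{-i}b)\leq y_0.\]
In the same way $y_0<\xi(a')$ for every $a'\in\mc C_{R'}\smallsetminus\{\gamma^+\}$. So $\xi$ is positive on $\mc W\cup\mc C_{R'}$, which completes the induction.

Thus $\rho$ is positive. The flag $\xi(\gamma^+)$ is the attracting flag of $\rho(\gamma)$, so the two constructions are inverse to each other.
\end{proof}

\subsection{Proof of Theorem~\ref{teo:closed}}

In the coordinates of Proposition~\ref{prop:coord}, an isomorphism of the boundary Levi systems is an element $B_1\in L_0$ with $C_2=B_1C_1^{-1}B_1^{-1}$. Rename $C_1$ as $A_1$, and number the handles of $S$ from $2$ to $g$. By Proposition~\ref{prop:glue}, $\Pos(\Sigma,G)$ is the quotient by $L_0$ of
\[\Bigl\{(A_i,B_i,u_\tau)\in L_0^{2g}\times U_{>0}^{4g-4}\ \Big|\ \prod_{i=1}^g[A_i,B_i]\prod_\tau n(u_\tau)=1,\ A_1\text{ expanding}\Bigr\}.\]
Drop the last condition for a moment, and split the equation as in Section~\ref{sec:split}, now with $k=0$. Since $\omega^{4g-4}=1$, equation~\eqref{eq:H} is the equation of $Y$. The quotient is thus $V\times Y/H$ with $\dim V=d$. By~\eqref{eq:shift}, the $\lambda_\beta(A_1)$ can be taken as $r$ of the coordinates, as in Corollary~\ref{cor:framed}. Hence
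\[\Pos(\Sigma,G)\simeq(0,\infty)^r\times\R^{d-r}\times Y/H.\]
This proves the theorem. \qed

\section{Cayley components}\label{sec:cayley}

We identify $Y/H$ with a moduli space of twisted Higgs bundles, and then compare numbers of components.

\subsection{Twisted Higgs bundles}

Fix a complex structure on $\Sigma$, with canonical bundle $\mc K$. For a line bundle $\mc L$, let $\mc M_{\mc L}(H)$ be the moduli space of polystable pairs $(E,\varphi)$, where $E$ is a holomorphic $K_\C$-bundle and $\varphi\in H^0(E(\mk s_\C)\otimes\mc L)$; see~\cite{GGM,Sch}.

The principal $\mk{sl}_2$-triple of $\mk g_\Theta$ is the magical triple of~\cite[Theorem~D]{BCGGO}, and the associated Cayley group is $A\times H$. Let $G$ be the full group of real points. By~\cite[Theorem~B]{BCGGO} there is an open and closed embedding $\Psi$ of
\[\mc M_{\mc K^{m+1}}(H)\times\bigoplus_jH^0(\mc K^{l_j+1})\]
into the character variety, where the $l_j$ are the exponents of $\mk g_\Theta$. Its image is $\mc P_e(G)$. The points with $\varphi=0$ are sent to products of a Hitchin representation for $\mk g_\Theta$ and a representation into $K$. These are positive by~\cite[Theorem~E]{BCGGO}.

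\begin{prop}\label{prop:higgs}
The spaces $Y/H$ and $\mc M_{\mc K^{m+1}}(H)$ are homeomorphic.
\end{prop}

\begin{proof}
If $\mk s=0$, both spaces are the finite set $K^{2g}$. Assume $\mk s\neq0$. Choose $q\in H^0(\mc K^{2m})$ with simple zeros; there are $N$ of them. Let $p\colon\Sigma'\to\Sigma$ be the double cover $\zeta^2=q$ in the total space of $\mc K^m$, with involution $\sigma$.

Let $\Gamma$ be the orbifold fundamental group of $\Sigma'/\sigma$. By Lemma~\ref{lem:disc} it has a presentation
\[\Gamma=\Bigl\langle\alpha_i,\alpha'_i,\delta_j\ \Big|\ \prod_i[\alpha_i,\alpha'_i]\prod_j\delta_j=1,\ \delta_j^2=1\Bigr\rangle\]
in which the $\alpha_i,\alpha_i'$ belong to $\pi_1(\Sigma')$. Send the generators to $a_i$, $b_i$ and $x_j\theta$. This identifies $Y$ with the set of homomorphisms $\Gamma\to H\rtimes\langle\theta\rangle$ that map $\pi_1(\Sigma')$ into $H$ and each $\delta_j$ to an $H$-conjugate of $\theta$.

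Let $\mc S$ be the moduli space of tuples $(Q,\nabla,\Phi,\tilde\sigma)$ of the following kind. The triple $(Q,\nabla,\Phi)$ is a solution of Hitchin's equations on $\Sigma'$, with $Q$ a $K$-bundle and $\Phi\in\Omega^1(Q(\mk s))$. The map $\tilde\sigma$ is an involution of $Q$ covering $\sigma$. It preserves $\nabla$, sends $\Phi$ to $-\Phi$, and is the identity on the fibers over the fixed points of $\sigma$. We compare both spaces with $\mc S$.

\emph{Holonomy.} The holonomy of $\nabla+\Phi$, extended by $\tilde\sigma$, gives a continuous map $\mc S\to Y/H$. For a point of $Y$, the image of $\pi_1(\Sigma')$ is stable under a Cartan involution, so its Zariski closure is reductive. By~\cite{Cor} there is a $\pi_1(\Sigma')$-equivariant harmonic map to $X$. The midpoint between this map and its translate by $\delta_1$ is harmonic and $\Gamma$-equivariant. It is the only such map: two of them are at constant distance, and they agree at the fixed point of $\delta_1$, because $x_1\theta$ has a single fixed point in $X$. Hence $\mc S\to Y/H$ is bijective.

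\emph{Descent.} A holomorphic $K_\C$-bundle on $\Sigma'$, with an involution over $\sigma$ that is trivial on the fibers over the fixed points, is the same as a pullback $p^*E$. Division by $\zeta$ identifies $p^*\mc K^{m+1}$ with the canonical bundle of $\Sigma'$, and $\sigma^*\zeta=-\zeta$. So the anti-invariant Higgs fields on $p^*E$ correspond to the sections $\varphi$ of $E(\mk s_\C)\otimes\mc K^{m+1}$.

The pair $(E,\varphi)$ obtained from a point of $\mc S$ is polystable. Indeed, apply the Chern--Weil proof that solutions are polystable~\cite{GGM} to the pullback of a parabolic reduction of $(E,\varphi)$. It gives the degree inequality. In the case of equality it gives a Levi reduction determined by the metric, which is invariant and so descends. This defines a map $\mc S\to\mc M_{\mc K^{m+1}}(H)$. It is continuous, since invariant local holomorphic trivializations can be chosen continuously in families.

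Conversely, let $(E,\varphi)$ be polystable. It carries a solution of the twisted Hitchin equation~\cite{GGM}. The pullback solves Hitchin's equation on $\Sigma'$, with the commutator term multiplied by a nonnegative function that vanishes only at the ramification points. Such a weight does not affect the Chern--Weil argument, so the pullback is polystable and has a harmonic metric. Taking a midpoint makes this metric invariant. Two invariant harmonic metrics differ by a unique automorphism with self-adjoint logarithm, which is then invariant. So $\mc S\to\mc M_{\mc K^{m+1}}(H)$ is bijective.

\emph{Properness.} The involution $\tilde\sigma$ is parallel and $K$ is compact. Hence forgetting $\tilde\sigma$ is a proper map from $\mc S$ to the moduli space of solutions on $\Sigma'$, that is, to the $H$-character variety of $\Sigma'$. Its composition with the Hitchin map of $\Sigma'$ is also proper. The first map factors through $Y/H$, and the second through $\mc M_{\mc K^{m+1}}(H)$. Our two continuous bijections are therefore proper. Their targets are locally compact and Hausdorff, so they are homeomorphisms.
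\end{proof}

Together with Theorem~\ref{teo:closed}, this gives:

\begin{cor}\label{cor:same}
The spaces $\Pos(\Sigma,G)$ and $\mc P_e(G)$ have the same finite number of connected components.
\end{cor}

\subsection{Connected components}

\begin{lem}\label{lem:components}
Let $K$ be connected and semisimple, and let $\delta=\deg\mc L>2g-2$.
\begin{enumerate}
\item Suppose that the nonzero weights of $\mk s_\C$ are roots of $K$ and have multiplicity one. Then $\mc M_{\mc L}(H)$ has $|\pi_1(K)|$ components, each containing a point with $\varphi=0$.
\item Let $H=\SL(3,\R)$ and $\mc L=\mc K^4$. Then exactly two components contain points with $\varphi=0$. Any other component contains the pair $(E_0,\varphi_0)$, where $E_0=\mc L\oplus\mc O_\Sigma\oplus\mc L^{-1}$ and $\varphi_0$ is the constant principal nilpotent field that lowers degrees.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a topological type in $\pi_1(K)$, and consider the stack of all pairs $(E,\varphi)$ of this type. The stack of bundles $E$ is smooth and irreducible of dimension $(g-1)\dim K$. Locally over it, the stack of pairs is the kernel of a map of vector bundles computing the cohomology of $E(\mk s_\C)\otimes\mc L$. So each of its irreducible components has dimension at least
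\[D=(g-1)\dim K+(\delta+1-g)\dim\mk s.\]
If $E$ is semistable, then $E(\mk s_\C)$ is semistable of degree $0$, and $H^1(E(\mk s_\C)\otimes\mc L)=0$. These pairs therefore form an irreducible open substack, which contains polystable pairs with $\varphi=0$.

Semistability of pairs is an open condition. So the semistable part of an irreducible substack has connected image in $\mc M_{\mc L}(H)$. It remains to find the irreducible components whose generic point is a semistable pair with $E$ unstable.

(1) The bundles of Harder--Narasimhan type $\mu\neq0$ have codimension
\[\sum_{\alpha(\mu)>0}(\alpha(\mu)+g-1),\]
the sum being over the roots of $K$~\cite{AB}. For such a bundle, $E(\mk s_\C)$ is self-dual and has a filtration with semistable quotients whose slopes are the numbers $\nu(\mu)$, for $\nu$ a weight of $\mk s_\C$. A semistable vector bundle has no sections if its slope is negative, and otherwise $h^0\leq\deg+\operatorname{rk}$. By Serre duality,
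\[h^1(E(\mk s_\C)\otimes\mc L)\leq\sum_{\nu(\mu)\geq\delta-2g+2}\bigl(\nu(\mu)-\delta+2g-1\bigr)\leq\sum_{\alpha(\mu)>0}\alpha(\mu).\]
This is smaller than the codimension. So the pairs over this stratum have dimension less than $D$, and the stack of pairs is irreducible.

(2) An unstable $\mathrm{SO}(3,\C)$-bundle has a unique isotropic line subbundle $M$ of degree $a>0$. For fixed $M$, these bundles form a stack of dimension $-\chi(M)=g-1-a$. The bundle $E(\mk s_\C)$ is filtered with successive quotients $M^2,M,\dots,M^{-2}$. If the pair is semistable, then $M$ is not $\varphi$-invariant. So the lowest nonzero term of $\varphi$ is a section of $M^{-j}\mc L$ with $j\in\{1,2\}$, and $ja\leq\delta$.

The pairs formed by $M$ and this section have dimension $\delta-ja$. The bundles $M^i\mc L$ with $i>-j$ have degree at least $\delta/2>2g-2$, so their $H^1$ vanishes. The locus of pairs with given $(a,j)$ thus has dimension at most
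\[(\delta-ja)+(g-1-a)+\sum_{i=1-j}^2(ia+\delta+1-g).\]
This equals $D-(a+g-1)$ for $j=2$, and $D-(\delta-a)$ for $j=1$. It reaches $D$ only if $j=1$ and $a=\delta$. In that case $M\simeq\mc L$, and $E\simeq E_0$ because $H^1(M)=0$. This locus is irreducible and contains the stable pair $(E_0,\varphi_0)$.
\end{proof}

\begin{lem}\label{lem:F4}
For $\mk g=\mk f_{4(4)}$ and $\Theta\neq\Delta$, the representation $\Psi(E_0,\varphi_0,0)$ lies in the Hitchin component and is $\Theta$-positive.
\end{lem}

\begin{proof}
Let $V_i$ be the irreducible $\mk{sl}_2$-module of dimension $2i+1$. Under $\mk{sl}_2\times\mk k_\C$ we have $\mk g_\C=V_1\oplus V_5\oplus(V_3\otimes\mk s_\C)\oplus\mk k_\C$~\cite{BCGGO}. The map $\Psi$ couples $E_0$ with the uniformizing bundle, and adds $\varphi_0$ to the uniformizing Higgs field. The resulting bundle is induced from $\mc K$ by a cocharacter whose weights on $\mk g_\C$ are the integers in
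\[[-1,1],\qquad[-5,5],\qquad4j+[-3,3]\ \ (|j|\leq2),\qquad\{0,\pm4\}.\]
The Higgs field is constant, of weight $-1$. The weights $0$ and $1$ each occur four times. So the cocharacter is regular and equals $1$ on each simple root. By semistability, the Higgs field has a nonzero component in each negative simple root space. This is the Higgs bundle of a Fuchsian representation into a principal $\mathrm{PGL}(2,\R)$ of $G$~\cite{Hit}.

By~\eqref{eq:extreme} we may take the principal nilpotent to be $e'=\sum_{\alpha\in\Delta}e'_\alpha$ with $e'_\beta\in c_\beta$ for $\beta\in\Theta$. The closure of $U_{>0}$ is a semigroup that contains each $\exp(c_\beta)$ and is normalized by $L_0$. By the Lie product formula, it contains $\exp(te')\cdot0$ for $t>0$. This flag is transverse to $0$, so it lies in $U_{>0}$ by (P3). Hence $t\mapsto\exp(te')\cdot0$ is increasing, and the limit curve is positive.
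\end{proof}

\subsection{Proof of Theorems~\ref{teo:cayley} and~\ref{teo:count}}

Consider the five algebras of Theorem~\ref{teo:count}, in the order listed there. The group $K$ is the compact form of the centralizer of the magical triple in the complex adjoint group. The nilpotent orbits are $B_3$, $D_4$, $D_4$, $D_4$ and $(3A_1)''$, and their centralizers are connected~\cite[Chapter~8]{CM}. The groups $K$ are $\mathrm{SO}(3)$, $\mathrm{PSU}(3)$, $\mathrm{PSp}(3)$, $\mathrm F_4$ and $\mathrm F_4$.

In the second case $\mk s_\C$ is the adjoint representation. In the last three cases its nonzero weights are the short roots, with multiplicity one. Lemma~\ref{lem:components}(1) gives $3$, $2$, $1$ and $1$ Cayley components in these four cases, and each contains a positive representation.

For $\mk f_{4(4)}$, Lemmas~\ref{lem:components}(2) and~\ref{lem:F4} give at most three Cayley components, each containing a positive representation. One of them is the Hitchin component. The bundle $E_0$ is topologically trivial. The component of the trivial pair contains a representation with centralizer $K$, whereas Hitchin representations have finite centralizer~\cite{Hit}. So there are exactly three. Theorem~\ref{teo:count} now follows from Corollary~\ref{cor:same}.

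Both $\Pos(\Sigma,G)$ and $\mc P_e(G)$ are unions of components of the character variety. By Corollary~\ref{cor:same}, they are equal as soon as one contains the other. For the first three rows of the table this is known, as recalled in the introduction. For the last row we have just seen that every Cayley component contains a positive representation, so $\mc P_e(G)\subset\Pos(\Sigma,G)$. This proves Theorem~\ref{teo:cayley}. \qed

\end{document}
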